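\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\allowdisplaybreaks

\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cinf}{C^\infty}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\begin{document}

\title{Energy quantization and compactness for isospectral potentials in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

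\begin{abstract}
Let $V_k$ be smooth potentials on a closed Riemannian $4$-manifold such that all operators $\Delta+V_k$ have the same spectrum.
We show that a subsequence converges weakly in $L^2$ to a smooth potential $V$, that the spectrum of $\Delta+V$ is the given one with a finite number $m$ of eigenvalues deleted, and that $\|V_k-V\|_{L^2}^2\to32\pi^2m$.
If $m=0$, the convergence is smooth.
It follows that all isospectral sets of potentials are compact on $S^4$, $\C P^2$, $S^2\times S^2$, $S^3\times S^1$, and on Zoll $4$-manifolds.
On an arbitrary closed $4$-manifold they are compact below the energy $32\pi^2$.
Whether $m>0$ can occur remains open.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the compactness problem for isospectral Schr\"odinger operators in the lowest dimension in which it is open.
Let $M$ be a closed $4$-dimensional Riemannian manifold with Laplace-Beltrami operator $\Delta\geq0$.
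For a real potential $V$ we write $H_V:=\Delta+V$.
We fix $V_0\in\Cinf(M)$ and denote by $\Iso(V_0)$ the set of all $V\in\Cinf(M)$ such that $H_V$ and $H_{V_0}$ have the same eigenvalues with the same multiplicities.
One would like to know whether $\Iso(V_0)$ is compact in the $\Cinf$-topology.

The heat invariants bound $\Iso(V_0)$ in $L^2(M)$, so we may consider a sequence $V_k\in\Iso(V_0)$ with a weak limit $V\in L^2(M)$.
Theorem~\ref{thm:main} describes such sequences without any further assumption.
The limit $V$ is smooth, the spectrum of $H_V$ is that of $H_{V_0}$ with a finite number $m$ of eigenvalues deleted, and
\begin{equation}\label{eq:quant}
\lim_{k\to\infty}\int_M(V_k-V)^2\,dx=32\pi^2\,m .
\end{equation}
If $m=0$, then $V_k\to V$ in $\Cinf(M)$.

The only obstruction to compactness is therefore an integer.
It vanishes whenever the spectrum of $\Delta$ has arbitrarily long gaps (Corollary~\ref{cor:gaps}).
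This solves the problem, for all $V_0$, on $S^4$, $\C P^2$, $S^2\times S^2$, and $S^3\times S^1$ with their standard metrics, on Zoll $4$-manifolds, and on their quotients.
For general $M$ we obtain compactness of $\Iso(V_0)$ as soon as
$$
\int_M\Big(V_0-\frac{\scal}{6}-c\Big)^2dx<32\pi^2
$$
for some $c\in\R$ (Corollary~\ref{cor:energy}).
We do not prove compactness for all $M$ and all $V_0$; see Remark~\ref{rem:open} for what is missing.
Along the way we show that a potential in $L^2(M)$ is smooth if its heat trace has a complete asymptotic expansion (Corollary~\ref{cor:smooth}).

On the circle, compactness goes back to McKean and van Moerbeke \cite{MM}.
Br\"uning \cite{Br} proved it in 1984 for closed manifolds of dimension $n\leq3$, and in higher dimensions under an a priori Sobolev bound.
Donnelly \cite{D} weakened this to a bound in $H^s$ with $s>n/2-2$, and he treated nonnegative potentials for $n\leq9$.
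Accounts of these results are given in \cite{DH,AP}.
For $n=4$ Donnelly's condition reads $s>0$, while the heat invariants supply $s=0$.
The $L^2$-norm is then scale invariant, and eigenfunctions may concentrate at points.
Corollary~\ref{cor:smooth} was known for bounded potentials, by Smith and Zworski \cite{SZ} on $\R^n$ and by Smith \cite{Sm} on manifolds.

The proof has two parts.
First, we take finite differences of the heat trace and obtain a superlinear recursion for the high frequency part of the potential.
Second, we show that each concentrating eigenfunction contributes at least $1$ to the constant term of the heat trace.
The remaining discrepancy between the spectra of $H_V$ and $H_{V_0}$ then has a sign, and this is the sign which the recursion tolerates.

\section{The heat trace}\label{sec:trace}

Throughout, $M$ is a closed Riemannian $4$-manifold and all functions are real.
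We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(M)$, and we put $\sigma:=\scal/6$.
Since $H^1(M)\subset L^4(M)$, there is a constant $S$ with
\begin{equation}\label{eq:sobolev}
\int_M|W|u^2\,dx\leq S\,\|W\|\,\|u\|_{H^1}^2,\qquad \|u\|_{H^1}^2:=\|du\|^2+\|u\|^2 .
\end{equation}
We set $\eps_0:=1/(2S)$.

Any $V\in L^2(M)$ is the sum of a bounded function and one of arbitrarily small norm.
Hence the form $Q_V(u):=\int_M(|du|^2+Vu^2)\,dx$ is closed on $H^1(M)$ and satisfies $Q_V(u)\geq\frac12\|u\|_{H^1}^2-C\|u\|^2$, locally uniformly in $V$.
It defines a self-adjoint operator $H_V$ with discrete spectrum.
Let $N_V(E)$ be the number of eigenvalues $\leq E$ and let
$$
Z_V(t):=\Tr(e^{-tH_V}).
$$
By the min-max principle and dominated convergence, $Z_V(t)$ is finite and depends continuously on $V\in L^2(M)$.

For smooth $U$ let $k_t^U(x,y)$ be the kernel of $e^{-tH_U}$, and let $p_t:=k_t^0$.
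The maximum principle gives
\begin{equation}\label{eq:max}
e^{-t\|U\|_\infty}p_t\leq k_t^U\leq e^{t\|U\|_\infty}p_t .
\end{equation}
We put $q_t(x,y):=(4\pi t)^{-2}e^{-d(x,y)^2/4t}$.
We fix $\iota>0$ below the injectivity radius and a smooth function $\chi_0$ on $M\times M$ which equals $1$ for $d\leq\iota/2$ and $0$ for $d\geq\iota$.

We need the heat kernel expansion for potentials which vary on a small scale $1/\nu$.
The construction by transport equations and Duhamel's principle is the usual one; see \cite[Ch.~2]{BGV}, and \cite{BP} for a version with a semi-classical parameter.

\begin{lem}\label{lem:parametrix}
Let $\nu\geq1$ and let $U\in\Cinf(M)$ satisfy $\|\nabla^\ell U\|_\infty\leq B_\ell\,\nu^{\ell+2}$ for all $\ell\geq0$.
Then there are smooth functions $u_j$ on $\{d\leq\iota\}$ such that for $N\geq2$ and $0<t\leq\nu^{-2}$
$$
\Big|k_t^U-\chi_0\,q_t\sum_{j=0}^Nt^ju_j\Big|\leq C\,t^{-2}(t\nu^2)^{N+1}.
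$$
The constant $C$ depends only on $M$, $N$, and the $B_\ell$.
\end{lem}

\begin{proof}
Let $u_0(\cdot,y)^{-2}$ be the volume density in normal coordinates about $y$ and let $x_r:=\exp_y(r\exp_y^{-1}x)$.
The transport equations are solved by
$$
u_j(x,y)=-u_0(x,y)\int_0^1r^{j-1}\big(u_0^{-1}H_Uu_{j-1}\big)(x_r,y)\,dr ,
$$
where $H_U$ acts on the first variable.
By induction, $|\nabla_x^\ell u_j|\leq C\nu^{2j+\ell}$.

Applying $\partial_t+H_U$ to $\chi_0q_t\sum_{j\leq N}t^ju_j$ yields $\chi_0q_tt^NH_Uu_N$, plus terms containing derivatives of $\chi_0$.
The latter are bounded by $C\nu t^{-3}e^{-\iota^2/16t}$.
So the total is at most $Ct^{N-2}\nu^{2N+2}$.
By \eqref{eq:max}, $e^{-sH_U}$ has norm at most $e^{B_0}$ on $L^\infty(M)$ for $s\leq\nu^{-2}$.
Duhamel's principle now bounds the error by $Ct^{N-1}\nu^{2N+2}$.
\end{proof}

The first coefficients are classical \cite[Sec.~4.1]{Gi}:
\begin{equation}\label{eq:coeff}
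u_0(x,x)=1,\quad u_1(x,x)=(\sigma-U)(x),\quad \int_Mu_2(x,x)\,dx=\tfrac12\|U-\sigma\|^2+\gamma,
\end{equation}
where $\gamma$ depends only on $M$.
Since $\chi_0u_0=1+\OO(d^2)$, the case $U=0$, $\nu=1$, $N=2$ of the lemma gives
\begin{equation}\label{eq:pq}
|p_t-q_t|\leq C\,t\,(q_{2t}+1)\qquad(0<t\leq1).
\end{equation}

Next we add a rough potential $W$ and remove the part of the heat trace which is linear in $W$:
\begin{equation}\label{eq:defF}
F_{U,W}(t):=Z_{U+W}(t)-Z_U(t)+t\int_MW(x)\,k_t^U(x,x)\,dx .
\end{equation}
The treatment of the quadratic term in the following lemma is that of \cite{SZ,Sm}.

\begin{lem}\label{lem:second}
Let $U\in\Cinf(M)$, let $W\in L^2(M)$ with $\|W\|\leq\eps_0$, and let $0<t\leq1$ with $t\|U\|_\infty\leq1$.
Then
$$
\Big|32\pi^2F_{U,W}(t)-\int_0^1\langle W,e^{-v(1-v)t\Delta}W\rangle\,dv\Big|
\leq C\big(t+t\|U\|_\infty+\|W\|\big)\|W\|^2 ,
$$
where $C$ depends only on $M$.
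In particular, $|F_{U,W}(t)|\leq C\|W\|^2$.
\end{lem}

\begin{proof}
By continuity we may assume that $W$ is bounded.
Iterating Duhamel's formula and using cyclicity of the trace we get $F_{U,W}(t)=\sum_{j\geq2}T_j$ with
$$
T_j=(-1)^j\,\frac tj\int\!\!\int_{M^j}\prod_{i=1}^jW(x_i)\,k^U_{s_i}(x_i,x_{i+1})\,dx\,ds_1\cdots ds_{j-1}.
$$
Here $x_{j+1}=x_1$, and the $s_i$ are positive with $s_1+\dots+s_j=t$.

Let $j\geq3$.
Put $w:=|W|$ and $R:=(\Delta+1/t)^{-1}$, and let $K$ be the operator $R^{1/2}wR^{1/2}$.
By \eqref{eq:sobolev} its norm is at most $S\|W\|\leq\frac12$.
By cyclic symmetry we may restrict the integral to the region where $s_j$ is the largest $s_i$, at the cost of a factor $j$.
There $p_{s_j}\leq Cj^2t^{-2}$.
We use \eqref{eq:max}, insert the factor $\exp(1-\sum_{i<j}s_i/t)\geq1$, and integrate $s_1,\dots,s_{j-1}$ over $(0,\infty)$.
This yields
$$
|T_j|\leq Cj^2t^{-1}\langle R^{1/2}w,K^{j-2}R^{1/2}w\rangle\leq Cj^2\|W\|^2(S\|W\|)^{j-2}.
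$$
Thus $\sum_{j\geq3}|T_j|\leq C\|W\|^3$.

For $j=2$ we have, with $s=vt$,
$$
32\pi^2T_2=\int_0^1\!\!\int_{M^2}W(x)\,(4\pi t)^2\big(k_s^Uk_{t-s}^U\big)(x,y)\,W(y)\,dx\,dy\,dv .
$$
We measure symmetric kernels by $\sup_x\int_M|\cdot|\,dy$, which bounds the operator norm by Schur's test.
By \eqref{eq:max}, replacing $k^U$ with $p$ changes the kernel by $\OO(t\|U\|_\infty)$.
We may assume $s\leq t/2$.
Then \eqref{eq:pq} shows that
$$
p_sp_{t-s}-q_sq_{t-s}=(p_s-q_s)\,q_{t-s}+p_s\,(p_{t-s}-q_{t-s})
$$
has size $\OO(t^{-1})$.
Finally, $(4\pi t)^2q_sq_{t-s}=q_{v(1-v)t}$, and this differs from $p_{v(1-v)t}$ by $\OO(t)$.
\end{proof}

For $V\in L^2(M)$ and $\nu\geq1$ we write
$$
V=U_\nu+W_\nu,\qquad U_\nu:=1_{[0,\nu^2]}(\Delta)V .
$$
Let $f$ lie in the range of $1_{[0,\nu^2]}(\Delta)$.
The interpolation inequality
$\|\nabla^\ell f\|_\infty\leq C\|f\|_{H^{\ell+3}}^{(\ell+2)/(\ell+3)}\|f\|^{1/(\ell+3)}$ gives
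\begin{equation}\label{eq:bernstein}
\|\nabla^\ell f\|_\infty\leq C_\ell\,\nu^{\ell+2}\|f\| .
\end{equation}
Hence Lemma~\ref{lem:parametrix} applies to $U_\nu$ with $B_\ell=C_\ell\|V\|$.

\begin{prop}\label{prop:a2}
For every $V\in L^2(M)$ we have, as $t\searrow0$,
$$
(4\pi t)^2Z_V(t)=\vol(M)+t\int_M(\sigma-V)\,dx+t^2\big(\tfrac12\|V-\sigma\|^2+\gamma\big)+o(t^2).
$$
\end{prop}

\begin{proof}
Fix a large $\nu$ and put $U=U_\nu$, $W=W_\nu$ in \eqref{eq:defF}.
By \eqref{eq:coeff} and Lemma~\ref{lem:second}, the first two terms are as claimed.
The rest, divided by $t^2$, equals
$$
\tfrac12\|U-\sigma\|^2+\gamma+\langle W,U-\sigma\rangle+\tfrac12\|W\|^2=\tfrac12\|V-\sigma\|^2+\gamma
$$
up to an error of at most $C\|W_\nu\|^3+o(1)$.
Now let $\nu\to\infty$.
\end{proof}

We will also use that a small set carries little of the heat trace.

\begin{lem}\label{lem:local}
Let $V\in L^2(M)$ and let $\phi_j$ be an orthonormal eigenbasis of $H_V$ with eigenvalues $\mu_j$.
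Let $0<\alpha\leq\eps_0^2/4$.
Then for all sufficiently small $t$ and all measurable $A\subset M$ with $\vol(A)\leq\alpha t^2$ we have
$$
\sum_je^{-t\mu_j}\int_A\phi_j^2\,dx\leq C\alpha ,
$$
where $C$ depends only on $M$.
\end{lem}

\begin{proof}
Put $G:=t^{-1}1_A$, so that $\|G\|^2\leq\alpha$.
Jensen's inequality gives
$$
Z_{V-G}(t)\geq\sum_je^{-tQ_{V-G}(\phi_j)}\geq Z_V(t)+\sum_je^{-t\mu_j}\int_A\phi_j^2\,dx .
$$
Fix $\nu$ with $\|W_\nu\|^2\leq\alpha$.
For small $t$ we apply Lemma~\ref{lem:second} to $W_\nu$ and to $W_\nu-G$ and get
$Z_{V-G}(t)-Z_V(t)\leq\int_Ak_t^{U_\nu}(x,x)\,dx+C\alpha\leq C\alpha$.
\end{proof}

\section{The regularity theorem}\label{sec:reg}

We say that a function $\Phi$ has a \emph{complete expansion} if $\Phi(t)\sim\sum_{j\geq0}c_jt^{j-2}$ as $t\searrow0$.
For smooth $V$ this holds for $Z_V$, by Lemma~\ref{lem:parametrix}.
We prove a converse which allows for an error term with a sign.

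\begin{thm}\label{thm:reg}
Let $M$ be a closed Riemannian $4$-manifold and let $\cV\subset L^2(M)$ be precompact.
Let $\Phi$ have a complete expansion.
Let $\eta\geq0$ be a measurable function such that
$$
Y(t):=t\int_0^\infty\eta(E)\,e^{-tE}\,dE\longrightarrow0\qquad(t\searrow0).
$$
If $Z_V=\Phi+Y$ for all $V\in\cV$, then $\cV$ is a bounded subset of $\Cinf(M)$.
\end{thm}

\begin{proof}
Put $\kappa(\nu):=\sup_{V\in\cV}\|W_\nu\|^2$.
This function is nonincreasing, and it tends to $0$ because $\cV$ is precompact.
It suffices to show that it decays faster than any power of $\nu$.
No constant below depends on $V\in\cV$ or on $\nu$.

\emph{Step 1: a recursion.}
Let $\delta,K>0$.
We claim that for all large $\nu$ and all $\nu'\in[1,\nu]$
\begin{equation}\label{eq:recursion}
\kappa(\nu^{1+\delta})\leq C\big(\nu'^2\nu^{-2-2\delta}+\kappa(\nu')^{1/2}\big)\kappa(\nu)+C\nu^{-K},
\end{equation}
where $C$ may depend on $\delta$ and $K$.

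Choose $N\geq2$ with $2\delta N\geq K+4$.
Put $\tau:=\nu^{-2-2\delta}$ and $F:=F_{U_\nu,W_\nu}$.
For large $\nu$, Lemmas~\ref{lem:parametrix} and \ref{lem:second} apply for $0<t\leq N\tau$.
We insert the expansions of $\Phi$ and $k_t^{U_\nu}$ into \eqref{eq:defF} and find
$$
|F(t)-Y(t)-P(t)|\leq C\nu^4(t\nu^2)^N\qquad(0<t\leq N\tau).
$$
Here $P$ is a linear combination of $t^{-2},\dots,t^{N-1}$ with coefficients depending on $V$ and $\nu$.
Since $F$ and $Y$ stay bounded as $t\searrow0$, $P$ is in fact a polynomial.
We set $Y(0):=0$ and $F(0):=P(0)$.
Then the last estimate and Lemma~\ref{lem:second} extend to $t=0$ by continuity.

Now apply the finite difference
$$
Lf:=\sum_{i=0}^N(-1)^i\binom Ni f(i\tau).
$$
We have $LP=0$ and $L(e^{-tE})=(1-e^{-\tau E})^N$.
Differentiation in $E$ shows $L(te^{-tE})\leq0$, hence $LY\leq0$.
Therefore $LF\leq C\nu^{-K}$.
Lemma~\ref{lem:second} turns this into
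\begin{multline*}
\int_0^1\big\langle W_\nu,(1-e^{-v(1-v)\tau\Delta})^NW_\nu\big\rangle\,dv\\
\leq C\big(\tau+\tau\|U_\nu\|_\infty+\kappa(\nu)^{1/2}\big)\kappa(\nu)+C\nu^{-K}.
\end{multline*}
Keeping only the eigenvalues of $\Delta$ above $1/\tau$, we see that the left side is at least $c\,\|W_{\nu^{1+\delta}}\|^2$ with $c=\int_0^1(1-e^{-v(1-v)})^Ndv>0$.
Applying \eqref{eq:bernstein} to $U_{\nu'}$ and to $U_\nu-U_{\nu'}$ gives $\|U_\nu\|_\infty\leq C(\nu'^2+\nu^2\kappa(\nu')^{1/2})$.
This proves \eqref{eq:recursion}.

\emph{Step 2: some power decay.}
Take $\delta=1/4$, $K=2$, and $\nu'=\nu$.
For $f(\nu):=\kappa(\nu)+\nu^{-1}$ and large $\nu$ we obtain
$$
f(\nu^{5/4})\leq Cf(\nu)^{3/2}+\nu^{-5/4}\leq C_1f(\nu)^{5/4}.
$$
So $g:=C_1^4f$ satisfies $g(\nu^{5/4})\leq g(\nu)^{5/4}$.
For large $\nu_0$ we have $g(\nu_0)=\nu_0^{-a}$ with some $a>0$.
Then $g(\nu)\leq\nu^{-a}$ along the sequence $\nu=\nu_0^{(5/4)^i}$.
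By monotonicity, $\kappa(\nu)\leq C\nu^{-4b}$ for all $\nu\geq1$ and some $b\in(0,1]$.

\emph{Step 3: arbitrary power decay.}
Given $\ell\geq1$, take $\delta=b/(2\ell)$, $K=2\ell$, and $\nu'=\sqrt\nu$.
The bracket in \eqref{eq:recursion} is then at most $C\nu^{-b}$.
Hence $h(\nu):=\nu^\ell\kappa(\nu)$ satisfies
$$
h(\nu^{1+\delta})\leq C\nu^{-b/2}h(\nu)+C\leq\tfrac12h(\nu)+C
$$
for all $\nu\geq\nu_1$, with some $\nu_1>1$.
Thus $h$ is bounded along the sequence $\nu_1^{(1+\delta)^i}$.
By monotonicity, $\kappa(\nu)\leq C\nu^{-\ell/2}$ for all $\nu\geq1$.
\end{proof}

Taking $\eta=0$ and a single potential we get

\begin{cor}\label{cor:smooth}
Let $M$ be a closed Riemannian $4$-manifold and let $V\in L^2(M)$.
Then $Z_V$ has a complete expansion if and only if $V$ is smooth.
In particular, an $L^2$-potential which is isospectral to a smooth one is smooth.\qed
\end{cor}

\section{The weak limit}\label{sec:limit}

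Let $V_0\in\Cinf(M)$ and let $\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of $H_{V_0}$.
By Proposition~\ref{prop:a2}, the quantities $\int_MV\,dx$ and $\|V-\sigma\|$ are constant on $\Iso(V_0)$.
So every sequence in $\Iso(V_0)$ has a weakly convergent subsequence.

In this section we fix a sequence $V_k\in\Iso(V_0)$ with weak limit $V\in L^2(M)$.
Adding a constant to all potentials we arrange $H_{V_0}\geq0$ and $H_V\geq0$.
Since $\int_MV\,dx=\int_MV_0\,dx$, Proposition~\ref{prop:a2} gives
\begin{equation}\label{eq:defD}
D:=\lim_{t\searrow0}\big(Z_{V_0}(t)-Z_V(t)\big)
=\frac{\|V_0-\sigma\|^2-\|V-\sigma\|^2}{32\pi^2}
=\lim_{k\to\infty}\frac{\|V_k-V\|^2}{32\pi^2}.
\end{equation}

We use two standard facts.
First, let $W\in L^2$ and let $u\in H^1_{\mathrm{loc}}(\Omega)$ solve $(\Delta+W)u=f\in L^2$ on an open set $\Omega$.
Testing with $\zeta^2u$ for $\zeta\in\Cinf_c(\Omega)$ gives the localization formula
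\begin{equation}\label{eq:IMS}
Q_W(\zeta u)=\int\big(|d\zeta|^2u^2+\zeta^2uf\big)\,dx .
\end{equation}
If $W$ has norm at most $\eps_0$ on the support of $\zeta$, then \eqref{eq:sobolev} and \eqref{eq:IMS} bound $\|\zeta u\|_{H^1}$ in terms of the $L^2$-norms of $u$ and $f$.

Second, in dimension $4$ no nonzero distribution with finite support lies in $H^{-2}$.
Hence for \emph{smooth} $W$, an $L^2$-solution of $(\Delta+W)u=f\in L^2$ off a finite set is a solution across that set.
We cannot yet apply this to $V$.

\medskip
\textbf{Construction of the limit eigenfunctions.}
We begin as in the concentration-compactness method \cite{L}.
After passing to a subsequence, the measures $V_k^2\,dx$ converge weakly.
Let $\Sigma$ be a nonempty finite set containing all atoms of mass $\geq\eps_0^2$ of the limit.
Every point outside $\Sigma$ has a neighborhood on which $V_k$ has norm at most $\eps_0$ for large $k$.

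Let $\cA$ be the space of finitely supported real sequences $a=(a_j)$, with Euclidean norm $|a|$, and put $\Lambda a:=(\lambda_ja_j)$.
Choose orthonormal eigenfunctions $H_{V_k}\psi_{k,j}=\lambda_j\psi_{k,j}$ and set $\psi_k^a:=\sum_ja_j\psi_{k,j}$.
By \eqref{eq:IMS}, $\psi_k^a$ is bounded in $H^1_{\mathrm{loc}}(M\setminus\Sigma)$.
Along a diagonal subsequence we have $\psi_k^a\to\psi^a$ for all $a\in\cA$, weakly in $L^2(M)$ and strongly in $L^2_{\mathrm{loc}}(M\setminus\Sigma)$.
The limit lies in $H^1_{\mathrm{loc}}(M\setminus\Sigma)$, depends linearly on $a$, and satisfies
\begin{equation}\label{eq:limiteq}
(\Delta+V)\psi^a=\psi^{\Lambda a}\qquad\text{on }M\setminus\Sigma .
\end{equation}

Let $B_\rho$ be the open $\rho$-neighborhood of $\Sigma$ and put
\begin{equation}\label{eq:defI}
I_a(\rho):=\lim_{k\to\infty}\int_{B_\rho}(\psi_k^a)^2\,dx=|a|^2-\int_{M\setminus B_\rho}(\psi^a)^2\,dx .
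\end{equation}
This is a nonnegative quadratic form in $a$.
It is nondecreasing in $\rho$ and dominates $\int_{B_\rho}(\psi^a)^2dx$.
We consider the linear subspace
$$
\cR:=\{a\in\cA\,|\,I_a(\rho)=\OO(\rho^3)\text{ as }\rho\searrow0\}.
$$
For small $\rho$ we choose a smooth function $\zeta_\rho:M\to[0,1]$ which vanishes on $B_\rho$, equals $1$ outside $B_{2\rho}$, and satisfies $|d\zeta_\rho|\leq C/\rho$.

\begin{lem}\label{lem:regular}
If $a\in\cR$, then $\psi^a\in H^1(M)$, $\|\psi^a\|=|a|$, and $Q_V(\psi^a)\leq\sum_j\lambda_ja_j^2$.
\end{lem}

\begin{proof}
Letting $\rho\searrow0$ in \eqref{eq:defI} gives $\|\psi^a\|=|a|$.
Hence $\psi_k^a\to\psi^a$ strongly in $L^2(M)$, and $\langle\psi^a,\psi^{\Lambda a}\rangle=\sum_j\lambda_ja_j^2$.
By \eqref{eq:IMS} and \eqref{eq:limiteq},
$$
Q_V(\zeta_\rho\psi^a)=\OO(\rho)+\int_M\zeta_\rho^2\,\psi^a\psi^{\Lambda a}\,dx\longrightarrow\sum_j\lambda_ja_j^2 .
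$$
The claim follows because a closed semibounded form is lower semicontinuous on $L^2(M)$.
\end{proof}

To treat the vectors outside $\cR$ we need an inequality of three-annulus type, compare \cite{Si}.

\begin{lem}\label{lem:annulus}
Let $\cE\subset\cA$ be a finite-dimensional subspace and let $0<\theta\leq1/4$.
Then for all sufficiently small $\rho$ and all $a\in\cE$
$$
I_a(\theta\rho)-I_a(\theta^2\rho)\leq\theta^4\big(2I_a(\rho)+\rho^3|a|^2\big).
$$
\end{lem}

\begin{proof}
Suppose this fails for $\rho_\ell\to0$ and $a_\ell\in\cE$.
We normalize $I_{a_\ell}(\rho_\ell)=1$.
Then $\theta^4\rho_\ell^3|a_\ell|^2\leq1$, so $\rho_\ell^2|\Lambda a_\ell|\to0$.
On the disjoint union of the unit balls in $T_xM$, $x\in\Sigma$, we put
$$
h_\ell(y):=\rho_\ell^2\,\psi^{a_\ell}(\exp_x(\rho_\ell y)).
$$
The rescaled metrics converge smoothly to the Euclidean one, and with respect to them $h_\ell$ has $L^2$-norm at most $1$.
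In the rescaled form of \eqref{eq:limiteq}, the potential has norm $\|V\|_{L^2(B_{\rho_\ell})}\to0$ and the right side has norm at most $\rho_\ell^2|\Lambda a_\ell|\to0$.
By \eqref{eq:IMS}, $h_\ell$ is bounded in $H^1_{\mathrm{loc}}$ of the punctured balls.

A subsequence therefore converges in $L^2_{\mathrm{loc}}$ of the punctured balls to a harmonic function $h$ with $\int h^2\leq1$.
Its singularities are removable.
Since $h^2$ is subharmonic, $\int_{|y|<\theta}h^2\leq\theta^4$.
On the other hand,
$$
\int_{\theta^2<|y|<\theta}h^2=\lim_{\ell\to\infty}\big(I_{a_\ell}(\theta\rho_\ell)-I_{a_\ell}(\theta^2\rho_\ell)\big)\geq2\theta^4,
$$
a contradiction.
\end{proof}

\begin{prop}\label{prop:codim}
The codimension of $\cR$ in $\cA$ is at most $D$.
\end{prop}

\begin{proof}
Let $\cE\subset\cA$ be a subspace of finite dimension $r\geq1$ with $\cE\cap\cR=0$.
We have to show $r\leq D$.
Fix a small $\theta\in(0,1/4]$.
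In this proof the constants $C$ depend only on $M$ and $\Sigma$.

\emph{Step 1: the mass concentrates.}
For $a\in\cE$ with $|a|=1$ put $b_i:=\theta^{-3i}I_a(\theta^i)$.
By Lemma~\ref{lem:annulus} there is an $i_0$, independent of $a$, such that
$$
b_{i+1}-\theta^3b_{i+2}\leq\theta(2b_i+1)\qquad(i\geq i_0).
$$
Suppose that for some $i\geq i_0$ we have
\begin{equation}\label{eq:growth}
b_{i+1}>\max(b_i,1).
\end{equation}
Then $\theta^3b_{i+2}\geq(1-3\theta)b_{i+1}$, so \eqref{eq:growth} also holds for $i+1$.
Since $a\notin\cR$, the sequence $b_i$ is unbounded, and hence \eqref{eq:growth} does hold for some $i\geq i_0$.
Thus \eqref{eq:growth} defines an increasing sequence of open sets which cover the unit sphere of $\cE$.
By compactness it holds on the whole sphere for large $i$.
Consequently, for $\rho=\theta^i$ with $i$ large and for all $a\in\cE$,
\begin{equation}\label{eq:conc}
I_a(\theta\rho)\geq(1-3\theta)I_a(\rho)\qquad\text{and}\qquad I_a(\rho)\geq\rho^3|a|^2 .
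\end{equation}

\emph{Step 2: localized states of low energy.}
Let $\chi:M\to[0,1]$ be smooth, supported in $B_\rho$, equal to $1$ on $B_{\rho/2}$, and such that $|d\chi|\leq C/\rho$.
By \eqref{eq:IMS},
$$
Q_{V_k}(\chi\psi_k^a)\leq C\rho^{-2}\int_{B_\rho\setminus B_{\theta\rho}}(\psi_k^a)^2\,dx+|\Lambda a|\,\|\chi\psi_k^a\| .
$$
The convergence in \eqref{eq:defI} is uniform on the unit sphere of $\cE$.
So by \eqref{eq:conc}, for large $k$ the integral is at most $4\theta I_a(\rho)$, while
$$
\|\chi\psi_k^a\|^2\geq\tfrac15I_a(\rho)\geq\tfrac15\rho^3|a|^2 .
$$
Hence the functions $\chi\psi_k^a$, $a\in\cE$, form an $r$-dimensional space.
On it the Rayleigh quotient of $Q_{V_k}$ is at most $C\theta\rho^{-2}+C_\cE\,\rho^{-3/2}$, with $C_\cE$ independent of $\rho$.
We take $i$ so large that the first term dominates, and we put
$$
t:=\rho^2/\sqrt\theta .
$$
By Jensen's inequality, an orthonormal basis $f_1,\dots,f_r$ of this space satisfies
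$\langle f_\ell,e^{-tH_{V_k}}f_\ell\rangle\geq e^{-C\sqrt\theta}$.

\emph{Step 3: comparison of the traces.}
Write $\zeta=\zeta_\rho$, and let $\phi_j$ and $\mu_j$ be as in Lemma~\ref{lem:local}.
The $f_\ell$ are supported in $B_\rho$, where $\zeta$ vanishes.
So the sum of $\zeta^2$ and the orthogonal projection onto their span is at most the identity.
This gives, for large $k$,
$$
Z_{V_0}(t)=Z_{V_k}(t)\geq re^{-C\sqrt\theta}+\sum_j\langle\zeta\phi_j,e^{-tH_{V_k}}\zeta\phi_j\rangle .
$$
Since $e^{-t\lambda}\geq e^{-t\mu_j}(1+t\mu_j-t\lambda)$ for all $\lambda$, the $j$-th summand is at least
$$
e^{-t\mu_j}\big((1+t\mu_j)\|\zeta\phi_j\|^2-tQ_{V_k}(\zeta\phi_j)\big).
$$
We have $(\zeta\phi_j)^2\in L^2(M)$, so $Q_{V_k}(\zeta\phi_j)\to Q_V(\zeta\phi_j)$.
By \eqref{eq:IMS}, the last expression therefore tends to $e^{-t\mu_j}\int_M(\zeta^2-t|d\zeta|^2)\phi_j^2\,dx$.
The summands themselves are nonnegative, and Fatou's lemma yields
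$$
Z_{V_0}(t)-Z_V(t)\geq re^{-C\sqrt\theta}-\frac{C}{\sqrt\theta}\sum_je^{-t\mu_j}\int_{B_{2\rho}}\phi_j^2\,dx .
$$
Now $\vol(B_{2\rho})\leq C\theta t^2$.
By Lemma~\ref{lem:local} the sum is at most $C\theta$ for large $i$.
Letting $i\to\infty$ we get $D\geq re^{-C\sqrt\theta}-C\sqrt\theta$, and $\theta\searrow0$ finishes the proof.
\end{proof}

\begin{thm}\label{thm:main}
Let $M$ be a closed Riemannian $4$-manifold and let $V_0\in\Cinf(M)$.
Every sequence in $\Iso(V_0)$ has a subsequence which converges weakly in $L^2(M)$.
If $V_k\in\Iso(V_0)$ converges weakly to $V$, then the following holds.
\begin{itemize}
\item[(i)] The potential $V$ is smooth.
\item[(ii)] The spectrum of $H_V$ arises from that of $H_{V_0}$ by deleting a finite number $m\geq0$ of eigenvalues, counted with multiplicity.
\item[(iii)] $\|V_k-V\|^2\to32\pi^2m$.
\item[(iv)] If $m=0$, then $V\in\Iso(V_0)$ and $V_k\to V$ in $\Cinf(M)$.
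\end{itemize}
\end{thm}

\begin{proof}
The first assertion was noted at the beginning of this section.
Let $m$ be the codimension of $\cR$.
By Proposition~\ref{prop:codim}, $m\leq D$.
The vectors in $\cR$ which are supported on $\{j\,|\,\lambda_j\leq E\}$ form a space of dimension at least $N_{V_0}(E)-m$.
Lemma~\ref{lem:regular} and the min-max principle therefore give
$$
\eta(E):=N_V(E)-N_{V_0}(E)+m\geq0 .
$$
By \eqref{eq:defD},
$$
0\leq Y(t):=t\int_0^\infty\eta(E)e^{-tE}\,dE=Z_V(t)-Z_{V_0}(t)+m\longrightarrow m-D
$$
as $t\searrow0$.
Hence $m=D$ and $Y(t)\to0$.
Since \eqref{eq:defD} holds for the full sequence, this proves (iii).
Theorem~\ref{thm:reg} with $\cV=\{V\}$ and $\Phi=Z_{V_0}-m$ proves (i).

Now that $V$ is smooth, \eqref{eq:limiteq} holds on all of $M$.
So $a\mapsto\psi^a$ maps $\cA_\lambda:=\ker(\Lambda-\lambda)$ into $\ker(H_V-\lambda)$, and every $\psi^a$ is smooth.
It follows that
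$$
I_a(\rho)=\beta(a)+\OO(\rho^4),\qquad\beta(a):=|a|^2-\|\psi^a\|^2\geq0 .
$$
Thus $\cR$ is the null space of the quadratic form $\beta$.
The decomposition $\cA=\bigoplus_\lambda\cA_\lambda$ is orthogonal for $\beta$.
Hence $m=\sum_\lambda m_\lambda$, where $m_\lambda$ is the rank of $\beta$ on $\cA_\lambda$.
Since $a\mapsto\psi^a$ is isometric on $\cR$, the multiplicity of $\lambda$ for $H_V$ is at least $\dim\cA_\lambda-m_\lambda$.

So the spectrum of $H_V$ arises from that of $H_{V_0}$ by deleting $m$ eigenvalues and adding $m'\leq\infty$ others.
Then \eqref{eq:defD} and monotone convergence give $D=m-m'$.
Therefore $m'=0$, which proves (ii).

If $m=0$, then $\{V_k\}$ is precompact in $L^2(M)$ by (iii).
By Theorem~\ref{thm:reg} with $\Phi=Z_{V_0}$ and $\eta=0$ it is bounded in $\Cinf(M)$.
Together with (ii) and the Arzel\`a-Ascoli theorem this proves (iv).
\end{proof}

\section{The isospectral set}\label{sec:compact}

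By Theorem~\ref{thm:main}, compactness of $\Iso(V_0)$ amounts to showing $m=0$ for every weakly convergent sequence.
We do this in three situations.

\begin{cor}\label{cor:gaps}
Let $M$ be a closed Riemannian $4$-manifold such that the gaps between consecutive eigenvalues of $\Delta$ are unbounded.
Then $\Iso(V_0)$ is compact in $\Cinf(M)$ for every $V_0\in\Cinf(M)$.
\end{cor}

\begin{proof}
Let $V$ and $m$ be as in Theorem~\ref{thm:main}.
By (i), $c:=\max(\|V\|_\infty,\|V_0\|_\infty)$ is finite.
There are arbitrarily large $E$ for which $[E-c,E+c]$ contains no eigenvalue of $\Delta$.
For such $E$ the min-max principle shows that $N_V(E)$ and $N_{V_0}(E)$ both equal the number of eigenvalues of $\Delta$ below $E$.
By (ii), $N_{V_0}(E)-N_V(E)=m$ for large $E$.
Hence $m=0$.
\end{proof}

The gap condition passes from $M$ to any manifold which is Riemannian covered by $M$.

\begin{exm}
The eigenvalues of $S^4$ are $j(j+3)$ and those of $\C P^2$ are $4j(j+2)$, so the condition holds.
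More generally, let $M$ be a Zoll manifold whose geodesics have length $2\pi$.
Then there are constants $\alpha$ and $C$ such that every eigenvalue of $\Delta$ lies within distance $C$ of one of the numbers $(j+\alpha/4)^2$, $j=0,1,\dots$, see \cite{W,CdV}.
Thus Corollary~\ref{cor:gaps} applies.
\end{exm}

\begin{exm}
Let $M=S^2(r_1)\times S^2(r_2)$ or $M=S^3(r_1)\times S^1(r_2)$, where $r_1^2/r_2^2$ is rational.
After an affine change, all eigenvalues are of the form $Ax^2+By^2$ with integers $x,y$ and fixed positive integers $A,B$.
There are infinitely many primes $p_1,p_2,\dots$ modulo which $-AB$ is not a square.
A value $Ax^2+By^2$ which is divisible by $p_i$ is divisible by $p_i^2$.
Given $\ell$, choose $n>0$ with $n+i\equiv p_i\pmod{p_i^2}$ for $i=1,\dots,\ell$.
Then none of $n+1,\dots,n+\ell$ is such a value.
Again Corollary~\ref{cor:gaps} applies.
\end{exm}

The next two corollaries require no assumption on the metric.

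\begin{cor}\label{cor:energy}
Let $M$ be a closed Riemannian $4$-manifold and let $V_0\in\Cinf(M)$.
The intersection of $\Iso(V_0)$ with any closed ball in $L^2(M)$ of radius $R<\sqrt{32}\,\pi$ is compact in $\Cinf(M)$.
In particular, $\Iso(V_0)$ is compact if
$$
\|V_0-\scal/6-c\|^2<32\pi^2
$$
for some $c\in\R$.
\end{cor}

\begin{proof}
Let $U$ be the center of the ball and let $V_k$ be a sequence in the intersection with weak limit $V$.
Then
$$
32\pi^2m=\lim_{k\to\infty}\big(\|V_k-U\|^2-\|V-U\|^2\big)\leq R^2,
$$
so $m=0$.
For the second statement note that the distance to $\sigma+c$ is constant on $\Iso(V_0)$.
\end{proof}

\begin{rem}
By the sharp Sobolev inequality, a potential on $\R^4$ can bind a state as soon as its squared $L^2$-norm exceeds $32\pi^2/3$.
The threshold in Corollary~\ref{cor:energy} is three times as large.
\end{rem}

\begin{cor}\label{cor:hbar}
Let $M$ be a closed Riemannian $4$-manifold and let $V_0\in\Cinf(M)$.
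A subset $\cV\subset\Iso(V_0)$ is precompact in $\Cinf(M)$ if and only if, for some $\hbar\in(0,1)$, the operators $\hbar^2\Delta+V$ with $V\in\cV$ have a common lower bound.
\end{cor}

\begin{proof}
The condition is clearly necessary.
Conversely, let $V_k\in\cV$ converge weakly.
If $\hbar^2\Delta+V_k\geq-C$, then $(1-\hbar^2)\|d\psi_{k,j}\|^2\leq\lambda_j+C$.
So all $\psi_k^a$ converge strongly in $L^2(M)$.
The form $\beta$ in the proof of Theorem~\ref{thm:main} then vanishes, and $m=0$.
\end{proof}

\begin{rem}\label{rem:open}
For $\hbar=1$ the lower bound in Corollary~\ref{cor:hbar} is automatic, but the proof breaks down.
We have not been able to exclude $m>0$ on a general $4$-manifold, and we know no example where it occurs.
By Theorem~\ref{thm:main}, such an example would produce two smooth potentials on the same closed manifold whose spectra are different but agree up to finitely many eigenvalues.
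Whether this can happen is the analogue for potentials of a question about metrics in Yau's list \cite{Y}; see \cite{AP,PS} for recent partial results.
\end{rem}

\begin{thebibliography}{BGV}

\bibitem[AP]{AP} C.~L. Aldana, C. P\'erez, \emph{On quasi-isospectrality of potentials and Riemannian manifolds}, Commun. Math. \textbf{34} (2026), arXiv:2202.06110.

\bibitem[BP]{BP} C. B\"ar, F. Pf\"affle, \emph{Asymptotic heat kernel expansion in the semi-classical limit}, Comm. Math. Phys. \textbf{294} (2010), 731--744.

\bibitem[BGV]{BGV} N. Berline, E. Getzler, M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem[Br]{Br} J. Br\"uning, \emph{On the compactness of isospectral potentials}, Comm. Partial Differential Equations \textbf{9} (1984), 687--698.

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, \emph{Sur le spectre des op\'erateurs elliptiques \`a bicaract\'eristiques toutes p\'eriodiques}, Comment. Math. Helv. \textbf{54} (1979), 508--522.

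\bibitem[DH]{DH} K. Datchev, H. Hezari, \emph{Inverse problems in spectral geometry}, in: Inside Out II, MSRI Publ. \textbf{60}, arXiv:1108.5755.

\bibitem[D]{D} H. Donnelly, \emph{Compactness of isospectral potentials}, Trans. Amer. Math. Soc. \textbf{357} (2005), 1717--1730.

\bibitem[Gi]{Gi} P.~B. Gilkey, \emph{Invariance theory, the heat equation, and the Atiyah-Singer index theorem}, 2nd ed., CRC Press, 1995.

\bibitem[L]{L} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, I}, Rev. Mat. Iberoamericana \textbf{1} (1985), 145--201.

\bibitem[MM]{MM} H.~P. McKean, P. van Moerbeke, \emph{The spectrum of Hill's equation}, Invent. Math. \textbf{30} (1975), 217--274.

\bibitem[PS]{PS} S. Pujahari, P.~P. Satpathy, \emph{Near isospectrality and spectral rigidity for compact locally symmetric manifolds}, arXiv:2606.09320.

\bibitem[Si]{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

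\bibitem[Sm]{Sm} H.~F. Smith, \emph{On the trace of Schr\"odinger heat kernels and regularity of potentials}, Trans. Amer. Math. Soc. \textbf{371} (2019), arXiv:1809.05614.

\bibitem[SZ]{SZ} H.~F. Smith, M. Zworski, \emph{Heat traces and existence of scattering resonances for bounded potentials}, Ann. Inst. Fourier \textbf{66} (2016), 455--475.

\bibitem[W]{W} A. Weinstein, \emph{Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. \textbf{44} (1977), 883--892.

\bibitem[Y]{Y} S.-T. Yau, \emph{Problem section}, in: Seminar on Differential Geometry, Ann. of Math. Stud. \textbf{102}, Princeton Univ. Press, 1982, 669--706.

\end{thebibliography}

\end{document}
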